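\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tSp}{\widetilde{Sp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[On commutator length in contactomorphism groups]{On quasimorphisms and commutator length in contactomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study commutator length in the identity component of the contactomorphism group of a closed contact manifold. This group is always simple, and it is uniformly perfect for the standard spheres. The quasimorphisms known in this setting are defined only on its universal cover. We prove that in every odd dimension at least three there are closed contact manifolds for which the group itself carries an infinite-dimensional space of homogeneous quasimorphisms, and so is not uniformly perfect. We also construct quasimorphisms for manifolds with a periodic Reeb flow, and thereby answer a question of Hedicke and Shelukhin on the contact Hofer norm. The construction lifts an isotopy to a covering, moves it to a real projective space through contact cuts, and evaluates Givental's non-linear Maslov index there.
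\end{abstract}

\maketitle

\section{Introduction}

Many transformation groups are perfect, and one may then ask whether they are \emph{uniformly perfect}, that is, whether a fixed number of commutators suffices to express every element. A non-zero homogeneous quasimorphism rules this out. For the identity component of the diffeomorphism group of a closed manifold, two contrasting results are known:
\begin{itemize}
\item[(A)] in all dimensions other than $2$ and $4$ the group is uniformly perfect (\cite{BIP}, \cite{Tsuboi1}, \cite{Tsuboi2});
\item[(B)] for an oriented surface of positive genus its space of homogeneous quasimorphisms is infinite-dimensional (\cite{BHW}).
\end{itemize}
We address the same problem for contactomorphisms.

Let $(V,\xi)$ be a closed connected cooriented contact manifold of dimension $2n-1\geq 3$. Write $G(V)$ for the identity component of its contactomorphism group and $\tG(V)$ for the universal cover of $G(V)$. Rybicki \cite{Rybicki} proved that $G(V)$ is perfect and simple. It is uniformly perfect for the standard spheres \cite{FPR} and, more generally, whenever $\xi$ is supported by an open book with flexible pages \cite{CM}.

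In the other direction, Givental \cite{Givental} constructed a quasimorphism on $\tG(\RP^{2n-1})$, and there are now such quasimorphisms for lens spaces and for other prequantization spaces (\cite{BZ}, \cite{GKPS}, \cite{Zapolsky}). All of them are positive on the loop formed by a periodic Reeb flow, so none descends to $G(V)$. Unbounded conjugation-invariant norms on contactomorphism groups or their universal covers are also known (\cite{Sandon}, \cite{CS}, \cite{FPR}), but such a norm does not by itself bound commutator length from below. As far as we know, it has remained open whether $G(V)$ can carry a non-zero homogeneous quasimorphism, and even whether it can fail to be uniformly perfect. We show that the contact version of (A) fails in every dimension, and that the behavior in (B) occurs.

\begin{theorem}\label{main}
For every $n\geq2$ there is a closed contact manifold $V$ of dimension $2n-1$ such that the space of homogeneous quasimorphisms on $G(V)$ is infinite-dimensional.
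\end{theorem}

The examples are the $\T^n$-bundles $V_\Gamma\to B\cong\T^{n-1}$ described in Section \ref{section bundles}. They carry a natural contact form $\alpha$ and their fibers are pre-Lagrangian tori. In dimension three, every torus bundle over the circle with monodromy in $SL(2,\Z)$ of trace greater than $2$ occurs. A function $f\in C^\infty(B)$ defines a contact Hamiltonian on $V_\Gamma$, and we denote its time-one map by $\phi_f$. Theorem \ref{main} follows from a more precise statement, in which $\|\cdot\|_\alpha$ is Shelukhin's contact Hofer norm \cite{Shelukhin}.

\begin{theorem}\label{bundles}
There is a dense subset $B_0\subset B$ and, for each $b\in B_0$, a homogeneous quasimorphism $\nu_b\colon G(V_\Gamma)\to\R$ such that
$$\nu_b(\phi_f)=f(b)\quad\text{for all } f\in C^\infty(B).$$
Moreover $|\nu_b(g)|\leq\|g\|_\alpha$ for all $g$, and $\nu_b$ vanishes on time-one maps of isotopies compactly supported in a Darboux chart.
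\end{theorem}

\begin{corollary}\label{corollary}
The simple group $G(V_\Gamma)$ is not uniformly perfect. For every $f\neq0$, both the commutator length and the fragmentation norm of $\phi_f^k$ grow linearly in $k$.
\end{corollary}

Quasimorphisms on $G(V)$ also exist in the presence of a periodic Reeb flow.

\begin{theorem}\label{periodic}
For every $n\geq2$ there is a closed manifold $V$ of dimension $2n-1$ with a contact form $\alpha$ whose Reeb flow is periodic, such that $G(V)$ carries $4^{n-1}-1$ linearly independent homogeneous quasimorphisms, each bounded by a multiple of $\|\cdot\|_\alpha$. In particular $V$ has a positive loop of contactomorphisms, and the contact Hofer norm is unbounded on $G(V)$.
\end{theorem}

Hedicke and Shelukhin ask in the introduction of \cite{HS} whether these last two properties can hold together. They expect so, and mention work in progress on the subject.

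Our method comes from the paper of Marinkovi\'c and Pabiniak \cite{MP}. They perform contact cuts on a contact toric manifold until it becomes a sphere or a lens space, and carry isotopies supported away from the cuts back to the original manifold, where they displace pre-Lagrangian tori. We carry isotopies the opposite way, in order to import rigidity. A suitable covering of $V$ is identified with an open subset of $\RP^{2n-1}$. An isotopy of $V$ is lifted to this covering, cut off, and extended to $\RP^{2n-1}$, where it has a homogenized Givental index $\overline\mu$.

Two things must be checked: that the cut-off does not matter, and that loops of contactomorphisms can be controlled. Both follow from the next estimate. Here $T=\{|z_1|=\dots=|z_n|\}\subset\RP^{2n-1}$ is the Clifford torus, and $\Delta_z(\phi)$ is the mean Maslov index of the linearization at $z$ of the lift of $\phi$ to $\C^n\setminus\{0\}$.

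\begin{theorem}\label{localization}
There is a constant $C$, depending only on $n$, such that every $\phi\in\tG(\RP^{2n-1})$ satisfies
$$\min_{z\in T}\Delta_z(\phi)-C\ \leq\ \overline\mu(\phi)\ \leq\ \max_{z\in T}\Delta_z(\phi)+C.$$
\end{theorem}

Several ingredients have earlier relatives. Borman and Zapolsky \cite{BZ} proved that $T$ is superheavy for $\overline\mu$, which Theorem \ref{localization} refines. Their transfer of quasimorphisms through contact reduction, based on Borman's \cite{Borman}, also uses a rigid subset to remove the ambiguity of an extension. Quasimorphisms were pulled back along embeddings into complex projective space in \cite{BEP}, and lifting to a covering is a classical device in Hofer geometry \cite{LM}. Subtracting two quasimorphisms so that the difference vanishes on loops is familiar for Hamiltonian groups, see for instance \cite{Kawamoto}. Our index estimate is modeled on the relations between action and index in Floer theory (\cite{EP}, \cite{GG}).

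The construction relies on the fundamental group of $V$, and it leaves the following open.

\begin{question}
Does $G(V)$ carry a non-zero homogeneous quasimorphism for some simply connected $V$, or for $V=\RP^{2n-1}$?
\end{question}

{\bf Organization.} Section \ref{section background} recalls quasimorphisms and the linear and non-linear Maslov indices. In Section \ref{section methods} we prove Theorem \ref{localization} and use it to build quasimorphisms from coverings. Section \ref{section bundles} applies this to torus bundles and proves Theorems \ref{main} and \ref{bundles} and Corollary \ref{corollary}. Theorem \ref{periodic} is proved in Section \ref{section periodic}.

\section{Background on quasimorphisms and Maslov indices}\label{section background}

Throughout, $O(1)$ denotes a quantity whose absolute value is bounded by a constant depending only on $n$.

\subsection{Contact isotopies and quasimorphisms}
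Contact isotopies start at the identity. They correspond to $\R_+$-equivariant Hamiltonian isotopies of the symplectization $SV$, whose Hamiltonians are homogeneous of degree one. A contact form $\alpha$ turns these Hamiltonians into functions $H_t$ on $V$. An element of $\tG(V)$ is {\bf non-negative} if it is generated by some $H_t\geq0$. For $\phi$ in $G(V)$ or $\tG(V)$, the {\bf contact Hofer norm} is
$$\|\phi\|_\alpha=\inf\int_0^1\max_V|H_t|\,dt,$$
the infimum being over all Hamiltonians generating $\phi$. It is subadditive. We write $R_s\in\tG(V)$ for the Reeb flow of $\alpha$ up to time $s$.

A {\bf Darboux chart} is an open subset contactomorphic to the standard $\R^{2n-1}$. The {\bf fragmentation norm} on $G(V)$ is the word length with respect to time-one maps of isotopies compactly supported in Darboux charts.

A real function $\nu$ on a group is a {\bf quasimorphism} if its defect $D=\sup|\nu(gh)-\nu(g)-\nu(h)|$ is finite. It is {\bf homogeneous} if $\nu(g^k)=k\nu(g)$ for all $k\in\Z$. We use the following standard facts \cite{Bavard}. The homogenization $\overline\nu(g)=\lim\nu(g^k)/k$ is a homogeneous quasimorphism with $|\overline\nu-\nu|\leq D$. A homogeneous quasimorphism is invariant under conjugation, is additive on commuting elements, and has absolute value at most $2Dk$ on a product of $k$ commutators. Since $\pi_1(G(V))$ is central in $\tG(V)$, a homogeneous quasimorphism on $\tG(V)$ which vanishes on $\pi_1(G(V))$ descends to $G(V)$.

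\subsection{The linear Maslov index}
On $\C^n$ put $u_j=\pi|z_j|^2$ and $z_j=|z_j|e^{2\pi i\vartheta_j}$. The Liouville form is
$$\lambda=\tfrac12\sum(x_jdy_j-y_jdx_j)=\sum u_j\,d\vartheta_j,$$
and the Hamiltonian $u_j$ generates the rotation $z_j\mapsto e^{2\pi it}z_j$. Let $P=\RP^{2n-1}$ with its standard contact structure, so that $SP=(\C^n\setminus\{0\})/\pm1$. A contact isotopy of $P$ lifts to a symplectic isotopy $\Phi_t$ of $\C^n\setminus\{0\}$ with $\Phi_t(cz)=c\Phi_t(z)$ for all real $c\neq0$. Linear symplectic isotopies are of this kind, which gives a homomorphism $\tSp(2n)\to\tG(P)$. Let $r_s$ be the class of the rotation $\{e^{2\pi ist}\}_{t\in[0,1]}$.

The {\bf mean index} $\Delta\colon\tSp(2n)\to\R$ is a continuous homogeneous quasimorphism. It equals $2\sum a_j$ on the path $\operatorname{diag}(e^{2\pi ia_jt})$, it vanishes on paths of unipotent matrices, and it takes integer values on loops. Every homogeneous quasimorphism on $\tSp(2n)$ is a multiple of $\Delta$. See \cite{BG} and \cite{SZ}.

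For $\phi\in\tG(P)$ with lift $\Phi_t$, let $D_z\phi\in\tSp(2n)$ be the class of the path $d\Phi_t(z)$, and set $\Delta_z(\phi)=\Delta(D_z\phi)$. This is continuous in $z$ and unchanged when $z$ is rescaled, so it is a continuous function on $P$. The chain rule gives
\begin{equation}\label{chain}
\Delta_z(\phi\psi)=\Delta_{\Psi_1(z)}(\phi)+\Delta_z(\psi)+O(1),\qquad \Delta_z(\phi^{-1})=-\Delta_{\Phi_1^{-1}(z)}(\phi).
\end{equation}

\begin{lemma}\label{toric}
Let $h(u_1,\dots,u_n)$ be smooth on $\R^n_{\geq0}\setminus\{0\}$ and homogeneous of degree one, and let $\phi_h^s\in\tG(P)$ be its flow up to time $s$. Then $\phi_h^s$ preserves every $u_j$, and
$$\Delta_z(\phi_h^s)=2s\sum_j\partial_jh(u(z))+O(1).$$
\end{lemma}
\begin{proof}
The flow is $\Phi_t(z)=U_t(z)z$ with $U_t(z)=\operatorname{diag}(e^{2\pi it\,\partial_jh(u(z))})$. Hence $d\Phi_t(z)=U_t(z)(1+tN)$, where
$$(N\zeta)_j=2\pi iz_j\sum_k\partial_j\partial_kh(u(z))\,du_k(\zeta).$$
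Each $du_k$ vanishes on the image of $N$, so $N^2=0$. Thus the path $1+tN$ has mean index zero, and the claim follows because $\Delta$ is a quasimorphism.
\end{proof}

\subsection{The non-linear Maslov index}\label{section givental}
We recall Givental's construction, in the form given in \cite{Theret} and \cite{GKPS}. Call a contact isotopy of $P$ {\bf small} if $d\Phi_t(z)$ stays in a fixed, sufficiently small neighborhood of the identity for all $t$ and $z$. Its endpoint $\Phi=\Phi_1$ then has a generating function $f\colon\C^n\to\R$, determined by $f(0)=0$ and
\begin{equation}\label{gf}
\nabla f\big(\tfrac12(z+\Phi(z))\big)=i\,(z-\Phi(z)).
\end{equation}
This function is even, homogeneous of degree two, of class $C^1$, and smooth away from the origin. Generating functions are composed by the formula
$$(F\sharp F')(q;\zeta,\zeta',\eta,\eta')=F(\zeta;\eta)+F'(\zeta';\eta')-2\langle\zeta'-q,\,i(\zeta-q)\rangle,$$
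where $\eta,\eta'$ are fiber variables.

Write $\phi\in\tG(P)$ as a product $\phi_m\cdots\phi_1$ of small isotopies, whose lifts have endpoints $\Phi^{(j)}$ with generating functions $f_j$. Composing these gives a function
\begin{equation}\label{composition}
F=Q+\sum_{j=1}^m f_j\circ\pr_j
\end{equation}
on a Euclidean space $E$. Here $E$, the quadratic form $Q$ and the linear maps $\pr_j\colon E\to\C^n$ depend only on $m$. The non-zero critical points $w$ of $F$ correspond to the fixed points $z\in\C^n\setminus\{0\}$ of $\Phi^{(m)}\circ\dots\circ\Phi^{(1)}$. Under this correspondence
$$\pr_j(w)=\tfrac12\big(z^{(j-1)}+z^{(j)}\big),\qquad\text{where } z^{(0)}=z,\quad z^{(j)}=\Phi^{(j)}(z^{(j-1)}).$$

Let $x$ generate $H^1(\mathbb PE;\Z_2)$. For an even function $F$ on $E$, homogeneous of degree two, let $\ind F$ be the least $j\geq0$ such that $x^j$ vanishes in the \v Cech cohomology of $\{F\leq0\}\subset\mathbb PE$. For a quadratic form this is the number of non-positive eigenvalues.

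\begin{theorem}[\cite{Givental}, \cite{BenSimon}, \cite{GKPS}]\label{givental}
The integer $\mu(\phi)=\ind Q-\ind F$ depends only on $\phi\in\tG(P)$. The function $\mu$ is a quasimorphism. It is non-negative on non-negative elements, and $\mu(r_k)=2nk$ for $k\in\Z$.
\end{theorem}

Let $\overline\mu$ be the homogenization of $\mu$. Its restriction to $\tSp(2n)$ is a multiple of $\Delta$ and takes the value $2n$ on $r_1$, so it equals $\Delta$. In particular $\mu=\Delta+O(1)$ on $\tSp(2n)$.

\section{Methods for constructing quasimorphisms}\label{section methods}

We first compare the non-linear Maslov index with the linear ones. We then use the comparison to transfer $\overline\mu$ to other manifolds.

\subsection{Linear and non-linear indices}

\begin{lemma}\label{hessian}
Let $w\neq0$ be a critical point of the function \eqref{composition}, corresponding to the fixed point $z$. Then $F$ is smooth near $w$, and the number of non-positive eigenvalues of its Hessian at $w$ is $\ind Q-\Delta_z(\phi)+O(1)$.
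\end{lemma}
\begin{proof}
The midpoints $w_j=\pr_j(w)$ are non-zero because the $\phi_j$ are small, so $F$ is smooth near $w$. Differentiating \eqref{gf} shows that the quadratic form $\frac12d^2f_j(w_j)$ is the generating function of the linear map $d\Phi^{(j)}(z^{(j-1)})$. Therefore
$$\tfrac12d^2F(w)=Q+\sum_j\tfrac12d^2f_j(w_j)\circ\pr_j$$
is the function \eqref{composition} associated with the factorization
$$D_z\phi=D_{z^{(m-1)}}\phi_m\cdots D_{z^{(0)}}\phi_1$$
into small linear isotopies. By Theorem \ref{givental}, its index is $\ind Q-\mu(D_z\phi)=\ind Q-\Delta_z(\phi)+O(1)$.
\end{proof}

\begin{lemma}\label{morse}
Let $X$ be a closed manifold and $J\geq0$ an integer. Let $g_s$, $s\in[0,S]$, be $C^1$ functions on $X$ which depend continuously on $s$ in the uniform norm. Assume that at each of its critical points in $g_s^{-1}(0)$ the function $g_s$ is smooth nearby and has a Hessian with at most $J$ non-positive eigenvalues. Then a class $a\in H^j(X;\Z_2)$ with $j>J$ vanishes on $\{g_0\leq0\}$ if and only if it vanishes on $\{g_S\leq0\}$.
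\end{lemma}
\begin{proof}
We show that the vanishing of $a$ on $\{g_s\leq0\}$ is a locally constant condition in $s$. Fix $s_0$, put $g=g_{s_0}$, and choose a Riemannian metric on $X$. The critical points of $g$ in $g^{-1}(0)$ form a compact set. It has an open neighborhood $U$ such that $g$ is smooth near $\overline U$, with a Hessian having at least $\dim X-J$ positive eigenvalues on $\overline U$. For small $\varepsilon>0$ we have $dg\neq0$ on the compact set $\{|g|\leq2\varepsilon\}\setminus U$.

Approximate $g$ by a smooth Morse function $g'$, in $C^1$ on $X$ and in $C^2$ on $\overline U$. We may assume that $|g-g'|<\varepsilon/2$, that $\pm\varepsilon$ are regular values of $g'$, and that all critical points of $g'$ in $\{|g'|\leq\varepsilon\}$ lie in $U$ and have Morse index at most $J$. Put $X_\pm=\{g'\leq\pm\varepsilon\}$. Then $H^j(X_+,X_-;\Z_2)=0$, so the restriction $H^j(X_+;\Z_2)\to H^j(X_-;\Z_2)$ is injective. For $s$ near $s_0$ we have $X_-\subset\{g_s\leq0\}\subset X_+$. For all such $s$, therefore, $a$ vanishes on $\{g_s\leq0\}$ exactly when it vanishes on $X_+$.
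\end{proof}

\begin{proposition}\label{comparison}
Every $\phi\in\tG(P)$ satisfies
$$\min_{z\in P}\Delta_z(\phi)-O(1)\ \leq\ \overline\mu(\phi)\ \leq\ \max_{z\in P}\Delta_z(\phi)+O(1).$$
\end{proposition}
\begin{proof}
By \eqref{chain}, the second inequality is the first one applied to $\phi^{-1}$. Put $a=\min_P\Delta_z(\phi)$. Since $\mu(r_s\phi)=2ns+\mu(\phi)+O(1)$, we can choose $S>0$ with $\mu(r_S\phi)\geq a$.

Factor $\phi=\phi_m\cdots\phi_1$ into small isotopies, and choose $k$ so large that $r_{S/k}$ is small. For $s\in[0,S]$, the factorizations $r_s\phi=(r_{s/k})^k\phi_m\cdots\phi_1$ give a continuous family of functions $F_s$ on one space $E$, with one quadratic form $Q$, such that
$$\mu(r_s\phi)=\ind Q-\ind F_s.$$
Let $g_s$ be the function on $\mathbb PE$ induced by the restriction of $F_s$ to the unit sphere.

By homogeneity, a critical point of $g_s$ with value zero is a critical point $w$ of $F_s$, and the Hessian of $g_s$ there is a restriction of $d^2F_s(w)$. For every $z$ and every $s\geq0$,
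$$\Delta_z(r_s\phi)=2ns+\Delta_z(\phi)+O(1)\geq a-O(1).$$
By Lemma \ref{hessian}, the family $g_s$ therefore satisfies the hypothesis of Lemma \ref{morse} for an integer $J$ with
$$\ind Q-a\leq J\leq\ind Q-a+O(1).$$
The choice of $S$ gives $0\leq\ind F_S\leq\ind Q-a\leq J$. Thus $x^{J+1}$ vanishes on $\{g_S\leq0\}$, and hence on $\{g_0\leq0\}$. This means that $\ind F_0\leq J+1$, so $\mu(\phi)\geq a-O(1)$.
\end{proof}

\subsection{Localization at the Clifford torus}

\begin{proof}[Proof of Theorem \ref{localization}]
Consider the Hamiltonian
$$h(u)=\frac1n\sum_ju_j-\Big(\frac1n\sum_ju_j^2\Big)^{1/2}.$$
By the Cauchy--Schwarz inequality $h\leq0$, so Theorem \ref{givental} gives $\overline\mu(\phi_h^s)\leq0$ for $s\geq0$. The function
$$\kappa=\sum_j\partial_jh=1-\frac{\frac1n\sum u_j}{(\frac1n\sum u_j^2)^{1/2}}$$
is defined on $P$, is invariant under $\phi_h^s$, is non-negative, and vanishes exactly on $T$. By \eqref{chain} and Lemma \ref{toric},
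\begin{equation}\label{twist}
\Delta_z(\phi\,\phi_h^s)=\Delta_{z'}(\phi)+2s\,\kappa(z')+O(1),\qquad z'=\phi_h^s(z).
\end{equation}

Put $a=\min_T\Delta_z(\phi)$. By continuity there is $\delta>0$ such that $\Delta_{z'}(\phi)\geq a-1$ wherever $\kappa(z')<\delta$. As $\Delta_{z'}(\phi)$ is bounded on $P$, for large $s$ we have $\Delta_{z'}(\phi)+2s\kappa(z')\geq a-1$ on all of $P$. Now \eqref{twist} and Proposition \ref{comparison} give $\overline\mu(\phi\,\phi_h^s)\geq a-O(1)$. Consequently
$$\overline\mu(\phi)=\overline\mu(\phi\,\phi_h^s)-\overline\mu(\phi_h^s)+O(1)\geq a-O(1).$$

For the upper bound put $b=\max_T\Delta_z(\phi)$ and take $s$ very negative. Then \eqref{twist} gives $\Delta_z(\phi\,\phi_h^s)\leq b+O(1)$ on $P$, while $\overline\mu(\phi_h^s)\geq0$. The same computation yields $\overline\mu(\phi)\leq b+O(1)$.
\end{proof}

\subsection{Coverings and transplanted isotopies}
A {\bf projective model} of $V$ consists of a connected covering $\widehat V\to V$ and a coorientation-preserving contact embedding $\widehat V\to P$ whose image contains $T$. We regard $\widehat V$ as an open subset of $P$.

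A contact isotopy $\phi_t$ of $V$ lifts to a contact isotopy $\widehat\phi_t$ of $\widehat V$, which in general does not extend to $P$. A {\bf transplant} of $\phi_t$ is a contact isotopy $\psi_t$ of $P$ which agrees with $\widehat\phi_t$, for all $t\in[0,1]$, on a fixed neighborhood of $T$.

\begin{lemma}\label{cutoff}
For every compact neighborhood $K\subset\widehat V$ of $T$, there is a transplant of $\phi_t$ which agrees with $\widehat\phi_t$ on $K$. It can be chosen with non-negative Hamiltonian if $\phi_t$ has one, and it can be chosen smoothly in compact smooth families.
\end{lemma}
\begin{proof}
The set $\bigcup_t\widehat\phi_t(K)$ is compact, as is the union of such sets over a compact family. Choose a compactly supported function $\chi\colon\widehat V\to[0,1]$ equal to $1$ near this set. Multiply the Hamiltonian of $\widehat\phi_t$ by $\chi$ and extend it by zero to $P$.
\end{proof}

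\begin{proposition}\label{transplant}
A projective model of $V$ determines a homogeneous quasimorphism $\nu\colon\tG(V)\to\R$, with defect $O(1)$, such that
$$\nu(\phi)=\overline\mu(\psi)+O(1)$$
whenever $\psi$ is a transplant of an isotopy representing $\phi$.
\end{proposition}
\begin{proof}
If an isotopy $\eta$ of $P$ is the identity near $T$ at all times, then $\Delta_z(\eta)=0$ on $T$, and Theorem \ref{localization} gives $\overline\mu(\eta)=O(1)$. For two transplants $\psi,\psi'$ of one isotopy, this applies to $\eta_t=\psi_t^{-1}\psi'_t$. Hence $\overline\mu(\psi')=\overline\mu(\psi)+O(1)$.

Next let $\phi^s_t$, $s\in[0,1]$, be a smooth homotopy of isotopies with fixed endpoints. The lift $\widehat\phi^s_1$ does not depend on $s$. Choose transplants $\psi^s_t$, smooth in $s$, which agree with $\widehat\phi^s_t$ on a fixed neighborhood of $T$. In $\tG(P)$ we have $\psi^1=\psi^0\eta$, where $\eta$ is the isotopy $s\mapsto(\psi^0_1)^{-1}\psi^s_1$. This isotopy is the identity near $T$, so $\overline\mu(\psi^1)=\overline\mu(\psi^0)+O(1)$.

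For each $\phi\in\tG(V)$, choose a representative and a transplant $\psi$ of it, and set $\nu_0(\phi)=\overline\mu(\psi)$. We have shown that other choices change this number by $O(1)$.

Given isotopies $\phi_t$ and $\phi'_t$, take any transplant $\psi'_t$ of $\phi'_t$. By Lemma \ref{cutoff} there is a transplant $\psi_t$ of $\phi_t$ which agrees with $\widehat\phi_t$ on a neighborhood of $\bigcup_t\widehat\phi'_t(T)$. Then $\psi_t\psi'_t$ is a transplant of $\phi_t\phi'_t$. Therefore
$$\nu_0(\phi\phi')=\overline\mu(\psi\psi')+O(1)=\nu_0(\phi)+\nu_0(\phi')+O(1).$$
So $\nu_0$ is a quasimorphism with defect $O(1)$, and we let $\nu$ be its homogenization.
\end{proof}

\subsection{Values on flows and on loops}
In this subsection $\nu$ is the quasimorphism of a projective model of $V$.

\begin{lemma}\label{lipschitz}
For every contact form $\alpha$ on $V$ and every $\phi\in\tG(V)$,
$$|\nu(\phi)|\leq\nu(R_1)\,\|\phi\|_\alpha.$$
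Moreover $\nu$ vanishes on isotopies compactly supported in a Darboux chart.
\end{lemma}
\begin{proof}
The powers of a non-negative element have non-negative transplants, so $\nu\geq0$ on non-negative elements. Let $A$ be the least integer greater than $\|\phi\|_\alpha$. Choose a Hamiltonian $H_t$ generating $\phi$ and a smooth function $a(t)\geq\max|H_t|$ with $\int_0^1a=A$. Put $A(t)=\int_0^ta$. The isotopy $R_{A(t)}\phi_t$ has Hamiltonian $a(t)+H_t\circ R_{-A(t)}\geq0$. Hence $\nu(R_A\phi)\geq0$, and
$$\nu(\phi)\geq-(\|\phi\|_\alpha+1)\,\nu(R_1)-O(1).$$
Apply this to $\phi^{\pm k}$, use $\|\phi^{\pm k}\|_\alpha\leq k\|\phi\|_\alpha$, divide by $k$ and let $k\to\infty$. This proves the inequality.

Now let $\phi$ be compactly supported in a Darboux chart. The flow $(x,y,z)\mapsto(e^{-s}x,e^{-s}y,e^{-2s}z)$ of the chart, cut off outside a large ball, extends to a contact flow $g_s$ of $V$. As $s\to+\infty$, the Hamiltonian of $g_s\phi_tg_s^{-1}$ tends uniformly to zero. Since $\nu$ is invariant under conjugation, $\nu(\phi)=0$.
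\end{proof}

\begin{lemma}\label{flows}
Let $\phi\in\tG(V)$ be the flow up to time one of an autonomous Hamiltonian on $SV$. Assume that, over a neighborhood of $T$, the pull-back of this Hamiltonian to $S\widehat V\subset SP$ is a function $h(u_1,\dots,u_n)$. Then $\nu(\phi)=2h(1,\dots,1)$.
\end{lemma}
\begin{proof}
After shrinking the neighborhood, we may assume that it is invariant under the torus action and that $h$ is the restriction of a function as in Lemma \ref{toric}. Then $\phi_h^k$ is a transplant of $\phi^k$. On $T$, Euler's identity gives $\sum_j\partial_jh=h(1,\dots,1)$. By Proposition \ref{transplant}, Theorem \ref{localization} and Lemma \ref{toric}, we get $k\nu(\phi)=2k\,h(1,\dots,1)+O(1)$ for all $k$.
\end{proof}

Assume now that $\pi_2(V)=0$, and let $\ell_t$ be a loop in $G(V)$ whose orbits are contractible. Lift it to a loop of symplectomorphisms of $SV$, and choose a disc spanning the orbit of a point $y\in SV$. A symplectic trivialization of $T(SV)$ over this disc turns the differentials of the loop at $y$ into a loop in $Sp(2n)$. Let $m(\ell)\in\Z$ be its mean index. This does not depend on the disc, since $\pi_2(V)=0$, nor on $y$, since $SV$ is connected. No projective model enters this definition.

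\begin{lemma}\label{loops}
If $\pi_2(V)=0$ and the loop $\ell$ has contractible orbits, then $\nu(\ell)=m(\ell)$.
\end{lemma}
\begin{proof}
Let $\psi$ be a transplant of $\ell$ with lift $\Psi_t$, and let $z\in\C^n\setminus\{0\}$ lie over $T$. Let $y$ be the image of $z$ in $SV$. A disc spanning the orbit of $y$ lifts to $S\widehat V$, and then to $\C^n\setminus\{0\}$, and the boundary of the lift is the path $\Psi_t(z)$. The constant frame of $\C^n$ gives a symplectic trivialization over the disc. Hence $D_z\psi$ is a loop of mean index $m(\ell)$.

The linearization at $z$ of a transplant of $\ell^k$ is the $k$-th power of this loop, so its mean index is $k\,m(\ell)$. This holds at all points over $T$. Proposition \ref{transplant} and Theorem \ref{localization} now give $k\nu(\ell)=k\,m(\ell)+O(1)$ for all $k$.
\end{proof}

We will also use the elementary fact that the orbits of a loop of diffeomorphisms of $V$ represent a central element of $\pi_1(V)$.

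\section{Quasimorphisms for torus bundles}\label{section bundles}

\subsection{The manifolds $V_\Gamma$}
Let $e_1,\dots,e_n$ be a basis of $\R^n$. Consider the group, isomorphic to $\R^{n-1}$, of linear maps of determinant one which are diagonal in this basis and have positive eigenvalues. Let $\Gamma\subset SL(n,\Z)$ be a lattice in this group.

\begin{example}\label{units}
For $n=2$, any matrix in $SL(2,\Z)$ with trace greater than $2$ generates such a group $\Gamma$. For arbitrary $n\geq2$, take a totally real number field of degree $n$ and let its totally positive units act on its ring of integers. The real embeddings of the field diagonalize this action, and the lattice condition is Dirichlet's unit theorem.
\end{example}

Write points of $T^*\T^n$ as $(\theta,p)$, with $\theta\in\R^n/\Z^n$ and $p\in(\R^n)^*$. Put
$$\mathcal C=\{p\mid\langle p,e_j\rangle>0\text{ for all }j\},\qquad\rho(p)=\prod_j\langle p,e_j\rangle^{1/n}.$$
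The cotangent lift of the action of $\Gamma$ preserves $\mathcal C$, $\rho$ and the Liouville form $\langle p,d\theta\rangle$. In logarithmic coordinates, $\Gamma$ acts on $\{\rho=1\}\cong\R^{n-1}$ by a lattice of translations. Therefore
$$V_\Gamma=(\T^n\times\{\rho=1\})/\Gamma,\qquad\alpha=\langle p,d\theta\rangle,$$
is a closed contact manifold. It fibers over $B=\{\rho=1\}/\Gamma\cong\T^{n-1}$, and its symplectization is $(\T^n\times\mathcal C)/\Gamma$. These manifolds are well known in contact topology, see for example \cite{MNW}. We view $f\in C^\infty(B)$ as a function on $\mathcal C$ which is invariant under $\Gamma$ and under scaling. The contact Hamiltonian $f$ then corresponds to the function $\rho f$ on the symplectization.

The manifold $V_\Gamma$ is aspherical, with fundamental group $\Z^n\rtimes\Gamma$. This group has trivial center. Indeed, an element commuting with $\Z^n$ lies in $\Z^n$, and $\Gamma$ fixes no non-zero vector, because for each $j$ some element of $\Gamma$ has $j$-th eigenvalue different from $1$. So every loop in $G(V_\Gamma)$ has contractible orbits.

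Let $B_0\subset B$ be the image of the set of rays in $\mathcal C$ that contain an integral point. It is dense in $B$.

\subsection{Projective models of $V_\Gamma$}

\begin{lemma}\label{models}
Let $p_0\in\mathcal C$ be an integral point, lying over $b\in B_0$. For arbitrarily large $c>0$ there is a projective model of $V_\Gamma$ whose quasimorphism satisfies
$$\nu(\phi_f)=\frac{2\rho(p_0)}{c}\,f(b)\quad\text{for all }f\in C^\infty(B).$$
Here $\phi_f$ stands for the class in $\tG(V_\Gamma)$ of the flow of $f$ up to time one.
\end{lemma}
\begin{proof}
The positive combinations of $e_1,\dots,e_n$ form an open cone in $\R^n$. It meets the rational affine hyperplane $\{v\mid\langle p_0,v\rangle=1\}$ in a non-empty relatively open set. Choose $n$ affinely independent rational points in this set. They are linearly independent. Multiplying them by any sufficiently divisible positive integer $c$, we obtain a basis $v_1,\dots,v_n\in2\Z^n$ of $\R^n$ such that
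$$\langle p,v_j\rangle>0\ \text{ for all }p\in\mathcal C,\qquad\langle p_0,v_j\rangle=c.$$
Let $\Lambda\subset\Z^n$ be the lattice generated by $v_1,\dots,v_n$ and $\frac12(v_1+\dots+v_n)$. Then
$$\widehat V=(\R^n/\Lambda)\times\{\rho=1\}$$
is a covering of $V_\Gamma$, with symplectization $(\R^n/\Lambda)\times\mathcal C$.

Write $\theta=\sum\vartheta_jv_j$ and set
\begin{equation}\label{embedding}
z_j=\sqrt{\langle p,v_j\rangle/\pi}\;e^{2\pi i\vartheta_j},\qquad j=1,\dots,n.
\end{equation}
The class of $\theta$ modulo $\Lambda$ determines $(\vartheta_1,\dots,\vartheta_n)$ exactly up to integer vectors and the vector $(\frac12,\dots,\frac12)$. So \eqref{embedding} defines an open embedding of $(\R^n/\Lambda)\times\mathcal C$ into $(\C^n\setminus\{0\})/\pm1$. It pulls $\lambda$ back to
$$\sum_j\langle p,v_j\rangle\,d\vartheta_j=\langle p,d\theta\rangle,$$
and it intertwines the $\R_+$-actions. Hence it induces a contact embedding $\widehat V\to P$.

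Under this embedding $u_j=\langle p,v_j\rangle$, and $u=(1,\dots,1)$ corresponds to $p=p_0/c$. Thus the image contains $T$, and we have a projective model. The Hamiltonian $\rho f$ depends only on $p$, hence only on $u$. Lemma \ref{flows} gives $\nu(\phi_f)=2\rho(p_0/c)f(b)$.
\end{proof}

\begin{remark}
The embedding \eqref{embedding} is a contact cut in coordinates (\cite{Lerman}, \cite{MP}). Cutting the cosphere bundle of $\R^n/\Lambda$ along the circles generated by $v_1,\dots,v_n$ produces $\RP^{2n-1}$, with moment cone $\{\langle p,v_j\rangle\geq0\}$. The covering $\widehat V$ is an open subset of that cosphere bundle which avoids the cuts. By moving the cuts we can make any fiber over $B_0$ play the role of the Clifford torus.
\end{remark}

\subsection{Descent to the contactomorphism group}

\begin{proof}[Proof of Theorem \ref{bundles}]
Let $\ell$ be a loop in $G(V_\Gamma)$. Its orbits are contractible, so by Lemma \ref{loops} the quasimorphism of every projective model takes the same value $m(\ell)$ on it. Apply this to the models of Lemma \ref{models}, with $p_0$ fixed. The Reeb flow is generated by $f=1$, so $\nu(R_1)=2\rho(p_0)/c$. Lemma \ref{lipschitz} gives
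$$|m(\ell)|=|\nu(\ell)|\leq\frac{2\rho(p_0)}{c}\,\|\ell\|_\alpha,$$
where the norm is taken in $\tG(V_\Gamma)$. Letting $c\to\infty$ we find $m(\ell)=0$. So the quasimorphism of every projective model vanishes on $\pi_1(G(V_\Gamma))$ and descends to $G(V_\Gamma)$.

Given $b\in B_0$, choose an integral point $p_0$ over $b$ and one model as in Lemma \ref{models}. Set
$$\nu_b=\frac{c}{2\rho(p_0)}\,\nu.$$
Then $\nu_b(\phi_f)=f(b)$ for all $f$. In particular $\nu_b(R_1)=1$, and the remaining assertions follow from Lemma \ref{lipschitz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Example \ref{units}, manifolds $V_\Gamma$ exist for all $n\geq2$. The set $B_0$ is infinite. A smooth function on $B$ can take arbitrary values at finitely many points, so the quasimorphisms $\nu_b$, $b\in B_0$, are linearly independent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
If $f\neq0$, then $f(b)\neq0$ for some $b\in B_0$. Let $D$ be the defect of $\nu_b$. If $\phi_f^k$ is a product of $l$ commutators, then $k|f(b)|\leq2Dl$. If it is a product of $l$ time-one maps of isotopies compactly supported in Darboux charts, then $k|f(b)|\leq Dl$. Linear upper bounds follow from subadditivity.
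\end{proof}

\section{Periodic Reeb flows and the contact Hofer norm}\label{section periodic}

If the Reeb flow is periodic, a single quasimorphism $\nu$ as above may be non-zero on the Reeb loop. In the example below we therefore compare several projective models.

\subsection{A quotient of a Heisenberg manifold}
Put $d=n-1$. Let $\lambda$ be the standard Liouville form on $\C^d$ and $\omega=d\lambda$. Consider
$$W=\C^d\times\R/\Z,\qquad\alpha=dt+\lambda.$$
The maps
$$\tau_a(w,t)=\big(w+a,\ t-\tfrac12\omega(a,w)\big)\quad(a\in\C^d),\qquad\sigma(w,t)=\big(-w,\ t+\tfrac12\big)$$
preserve $\alpha$. They satisfy $\sigma^2=1$ and $\sigma\tau_a\sigma=\tau_{-a}$, and $\tau_a\tau_b=\tau_{a+b}$ whenever $\omega(a,b)\in2\Z$.

Let $\Lambda=4(\Z+i\Z)^d$. The maps $\tau_a$, $a\in\Lambda$, together with $\sigma$, generate a group $\Pi\cong\Lambda\rtimes\Z_2$ which acts properly and cocompactly on $W$. The action is free. Indeed, $\tau_a$ moves every $w$ when $a\neq0$, and $\tau_a\sigma$ fixes the coordinate $w$ only when $w=a/2$, in which case it shifts $t$ by $\frac12$. Thus
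$$V=W/\Pi$$
is a closed aspherical contact manifold of dimension $2n-1$. Its Reeb flow $(w,t)\mapsto(w,t+s)$ is periodic, and $R_1$ is a positive loop.

The group $\Pi$ has trivial center. So the center of $\pi_1(V)$ is contained in $\pi_1(W)=\Z$, which is generated by the orbits of the loop $R_1$. It follows that every element of $\pi_1(G(V))$ has the form $R_1^k\,\ell$, where $\ell$ has contractible orbits.

\subsection{One projective model for each exceptional orbit}
Write the symplectization of $W$ as $W\times\R_+$ with Liouville form $s\alpha$. The map
$$(w,t,s)\longmapsto\Big(\sqrt s\,w,\ \sqrt{s/\pi}\;e^{2\pi it}\Big)\in\C^d\times\C$$
is a diffeomorphism onto $\{z_n\neq0\}$. It pulls the Liouville form of $\C^n$ back to $s\alpha$, and it turns $\sigma$ into $-1$. So it identifies $W/\sigma$ with the open subset $\{z_n\neq0\}$ of $P$. We have $u_n=s$ and $u_j=\pi s|w_j|^2$ for $j\leq d$. In particular $T$ corresponds to the set where $\pi|w_j|^2=1$ for all $j$.

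For $c\in\frac12\Lambda$ we have $\tau_c\sigma\tau_c^{-1}=\tau_{2c}\sigma\in\Pi$. Hence $\tau_c$ induces a covering $W/\sigma\to V$ which preserves the contact forms. Together with the inclusion $W/\sigma\subset P$, it is a projective model of $V$. Denote its quasimorphism by $\nu_c$.

\begin{proof}[Proof of Theorem \ref{periodic}]
Let $c$ run through a set of representatives of $\frac12\Lambda/\Lambda$, which has $4^d$ elements, and let $\beta_c$ be arbitrary real numbers. The closed polydiscs of radius $\frac34$ centered at the points of $\frac12\Lambda$ are pairwise disjoint. The maps $w\mapsto\pm w+a$, $a\in\Lambda$, permute them and preserve the classes of their centers modulo $\Lambda$. So there is a smooth function $f(w)$, invariant under these maps, which equals $\beta_c$ on the polydisc centered at $c$. It defines a contact Hamiltonian on $V$.

Since $1/\sqrt\pi<\frac34$, the pull-back of this Hamiltonian to the model indexed by $c$ equals $\beta_cs=\beta_cu_n$ over a neighborhood of $T$. By Lemma \ref{flows},
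\begin{equation}\label{values}
\nu_c(\phi_f)=2\beta_c.
\end{equation}
Taking $f=1$ gives $\nu_c(R_1)=2$ for every $c$.

By Lemma \ref{loops}, and since $\pi_1(G(V))$ is abelian,
$$\nu_c(R_1^k\,\ell)=2k+m(\ell)$$
for every loop $\ell$ with contractible orbits. The right-hand side does not depend on $c$. Therefore the differences $\nu_c-\nu_0$ vanish on $\pi_1(G(V))$ and descend to $G(V)$. By \eqref{values}, the $4^d-1$ differences with $c\notin\Lambda$ are linearly independent. Lemma \ref{lipschitz} gives
$$|(\nu_c-\nu_0)(g)|\leq4\,\|g\|_\alpha\quad\text{for all }g\in G(V).$$
Finally, choose $f$ with $\beta_0=0$ and $\beta_c=1$ for some $c\notin\Lambda$. Then $\|\phi_f^k\|_\alpha\geq k/2$ in $G(V)$ for all $k\geq1$, so the contact Hofer norm is unbounded.
\end{proof}

\end{document}
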